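\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\uR}{\underline R}
\newcommand{\Tac}{T_{\mathrm{ac}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{Limits of K\"ahler metrics with scalar curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The search for a best metric in a K\"ahler class goes back to E. Calabi. T. Aubin \cite{A} and S. T. Yau \cite{Y} found K\"ahler--Einstein metrics when the first Chern class is negative or zero, and Calabi \cite{Ca} then widened the question to include constant scalar curvature K\"ahler (cscK) metrics. For this problem X. Chen \cite{C2} fixed a K\"ahler form $\alpha$ and proposed the path of twisted cscK metrics
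\begin{align}\label{path}
t(R_\varphi-\uR)-(1-t)(\tr_\varphi\alpha-\underline\alpha)=0,
\end{align}
where underlines denote averages. Y. Zeng \cite{Z} and Y. Hashimoto \cite{H} proved that the path can be started from any given K\"ahler metric. Chen and J. Cheng \cite{CC1,CC2} proved that it reaches $t=1$ when the K-energy is proper, and properness has now been characterized algebraically \cite{BJ,DZ,Tr}.

These results do not say what becomes of the metrics when the path stops. In the K\"ahler--Einstein problem the path has Ricci curvature bounded from below, and the theory of its limits rests on this fact. In a general class, the curvature bound given by \eqref{path} is only
\begin{align}\label{lower}
R_\varphi\ \ge\ \uR-\frac{1-t}{t}\,\underline\alpha .
\end{align}
Degenerations in this generality have been described mostly in examples with symmetry; see for instance \cite{TZ}.

We are thus led to the K\"ahler case of a well known problem of M. Gromov: what can be said about limits of metrics whose scalar curvature is bounded from below? Gromov \cite{G} and R. Bamler \cite{Ba} proved that the bound survives $C^0$ convergence of the metric tensors. Gromov also asked for a weak notion of convergence in which tori of almost nonnegative scalar curvature tend to flat tori; see \cite{So} for the related compactness and stability conjectures. Results in arbitrary dimension use further hypotheses, such as the entropy bound of Lee--Naber--Neumayer \cite{LNN}. For K\"ahler tori, J. Chu and M.-C. Lee \cite{CL} used the K\"ahler--Ricci flow to obtain weak convergence of non-collapsing sequences.

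In this paper we give a compactness theorem on a closed K\"ahler manifold which assumes no analytic bound besides the one on scalar curvature. K\"ahler metrics in converging classes always have a subsequence converging weakly to a closed positive current $T$. We write $\Tac$ for the absolutely continuous part of $T$ and $\nu(T,x)$ for its Lelong numbers, and we put
\[
Z_\tau=\{x:\nu(T,x)\ge\tau\},\qquad Z=\bigcup_{\tau>0}Z_\tau .
\]
Each $Z_\tau$ is a proper analytic subset \cite{Siu}. Our main theorem is the following.

\begin{thm}\label{main}
Let $(M,\omega)$ be a closed K\"ahler manifold and $\kappa$ a continuous function on $M$. Let $\omega_j$ be K\"ahler metrics with $[\omega_j]\to[\omega]$ and $R(\omega_j)\ge\kappa-o(1)$. After passing to a subsequence, $\omega_j$ converges weakly to a current $T$ and the following hold.
\begin{enumerate}
\item[(i)] The densities $\omega_j^n/\omega^n$ converge to an integrable function $f$, almost everywhere and in $L^1$ on compact subsets of $M\setminus Z$. The measures $\omega_j^n$ converge weakly to $f\omega^n+\mu$, where $\mu\ge0$ and $\mu(M\setminus Z_\tau)\le C\tau$ for all $\tau>0$. In particular $\mu$ is carried by $Z$.
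\item[(ii)] Either $f=0$ almost everywhere, or $f>0$ almost everywhere and the metrics $\omega_j$ themselves converge almost everywhere to $\Tac$.
\item[(iii)] In the second case, $R(T)\ge\kappa$ on every open set where $T$ is a smooth K\"ahler metric.
\end{enumerate}
\end{thm}

By \eqref{lower}, the theorem applies at the time where Chen's path stops, in every K\"ahler class. Along a subsequence, the twisted cscK metrics either send all their volume into countably many subvarieties, or converge almost everywhere to a nondegenerate measurable metric. The first alternative of (ii) does occur, as one sees by pulling back the Fubini--Study metric by diverging automorphisms of $\mathbb P^n$.

When the limit is smooth, we obtain the Gromov--Bamler theorem with $C^0$ convergence replaced by convergence in the sense of distributions.

\begin{cor}\label{closure}
If K\"ahler metrics $\omega_j$ on a closed manifold satisfy $R(\omega_j)\ge\kappa-o(1)$ and converge weakly to a smooth K\"ahler metric $\omega$, then $R(\omega)\ge\kappa$. Moreover $\omega_j\to\omega$ and $\omega_j^n\to\omega^n$ in $L^1$.
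\end{cor}

The infimum of the scalar curvature is at most $\uR$, with equality only for cscK metrics. Our second theorem says that this rigidity is stable. It covers flat tori, ball quotients, projective space and every other cscK manifold.

\begin{thm}\label{stab}
Let $\omega$ be a cscK metric on a closed manifold $M$. For every $\eta>0$ there is $\varepsilon>0$ with the following property. If $\omega'\in[\omega]$ is a K\"ahler metric with $R(\omega')\ge\uR-\varepsilon$, then for some $g\in\Aut_0(M)$,
\[
\int_M|g^*\omega'-\omega|_\omega\,\omega^n+\int_M|(g^*\omega')^n-\omega^n|\le\eta .
\]
\end{thm}

For tori the estimate is explicit, and uniform in the complex structure and the class.

\begin{thm}\label{torus}
Let $\omega'$ be a K\"ahler metric on a complex torus $M$ of dimension $n$. Let $\omega$ be the flat metric in its class, with volume $V$ and diameter $D$. If $R(\omega')\ge-\varepsilon D^{-2}$, then
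\[
\frac1V\int_M|\omega'^n-\omega^n|\le C_n\varepsilon^{1/2},\qquad
\frac1V\int_M|\omega'-\omega|_\omega\,\omega^n\le C_n\varepsilon^{1/4}.
\]
\end{thm}

All these statements concern metric tensors and volume forms. We make no claim about distance functions.

The difficulty is that a lower bound on scalar curvature controls neither the oscillation of the potential nor the entropy. Thus the estimates of \cite{CC1} do not apply, and weak convergence by itself says nothing about volume forms. After recalling the tools in Section \ref{sec2}, we attach to each metric $\omega'$ in Section \ref{sec3} a comparison metric $\chi$, which essentially solves $\chi=\omega'-\tau\Ric(\chi)$. This is the equation of Rubinstein's Ricci iteration \cite{Ru} and of the continuity method of La Nave--Tian \cite{LT}. The maximum principle gives $\chi^n\le(1+C\tau)\omega'^n$. Since the total volumes differ by $O(\tau)$, the two metrics are close on most of $M$, however degenerate $\omega'$ is. In Section \ref{sec4} we prove compactness for the comparison metrics with $\tau$ fixed and then let $\tau\to0$. In Section \ref{sec5} we show that small Lelong numbers cannot appear when $\inf R$ tends to $\uR$, and we exclude large ones by a connectedness argument.

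Using a smoothing which preserves the curvature bound is Bamler's idea \cite{Ba}. For a fixed class, the inequality in Corollary \ref{closure} could also be approached by combining his argument with the weak K\"ahler--Ricci flow of \cite{DL}. Other borrowed ideas are credited where they are used.

The letters $C$ and $c$ denote positive constants independent of $j$ and $\tau$, which may change from line to line. A dependence on $\tau$ is shown by a subscript.

\section{Preliminary}\label{sec2}

Let $(M,\omega)$ be a connected closed K\"ahler manifold of dimension $n$, and $V=\int_M\omega^n$. We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta_\gamma=\tr_\gamma dd^c$ and $R(\gamma)=\tr_\gamma\Ric(\gamma)$. The average $\uR(\gamma)$ depends only on $[\gamma]$, and $\uR=\uR(\omega)$. Lebesgue spaces and convergence in measure refer to $\omega^n$. Lelong numbers are normalized by $\nu(\log|z|,0)=1$. We use the following known results.

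\medskip
\noindent(F1) \cite{A,Y}. Let $\theta$ be a K\"ahler form, $\Omega$ a smooth positive volume form and $a>0$. Then $(\theta+dd^cw)^n=e^{aw}\Omega$ has a unique smooth solution with $\theta+dd^cw>0$. A solution also exists for $a=0$ if $\int_M\Omega=\int_M\theta^n$.

\medskip
\noindent(F2) The $2\omega$-plurisubharmonic functions $u$ with $\sup u=0$ form a compact subset of $L^p$ for every $p<\infty$, and their Lelong numbers are uniformly bounded \cite{GZ}. They satisfy $\int_Me^{-\alpha_0u}\omega^n\le C$ for some $\alpha_0>0$ \cite{T}. If such functions $u_j$ converge to $u$ in $L^1$, and $p\,\nu(u,\cdot)<2$ on a compact set $K$, then $\limsup_j\int_Ke^{-pu_j}\omega^n<\infty$ (Skoda's theorem together with \cite{DK}).

\medskip
\noindent(F3) \cite{K,DDGHKZ}. Let $\theta$ range over a $C^\infty$-bounded set of K\"ahler forms with $\theta\ge\omega/2$. If $\theta+dd^cw>0$, an $L^2$ bound on $(\theta+dd^cw)^n/\omega^n$ gives a uniform H\"older bound on $w-\sup w$.

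\medskip
\noindent(F4) The Chern--Lu inequality \cite[Section 7]{JMR}. If $\chi$ is K\"ahler and $\Ric(\chi)\ge-a\chi-b\omega$ with $a,b\ge0$, then
\[
\Delta_\chi\log\tr_\chi\omega\ge-a-(b+C)\tr_\chi\omega,
\]
where $C$ depends only on $\omega$.

\medskip
\noindent(F5) For a K\"ahler form $\theta$ and $\theta_v=\theta+dd^cv>0$, the energy and the K-energy are
\begin{align*}
E_\theta(v)&=\frac1{n+1}\sum_{i=0}^n\int_Mv\,\theta_v^i\wedge\theta^{n-i},\\
\cK_\theta(v)&=\int_M\log\frac{\theta_v^n}{\theta^n}\,\theta_v^n+\uR(\theta)E_\theta(v)-\sum_{i=0}^{n-1}\int_Mv\Ric(\theta)\wedge\theta_v^i\wedge\theta^{n-1-i}.
\end{align*}
The first term of $\cK_\theta$ is the entropy. For smooth K\"ahler potentials $u$ and $v$, let $\xi$ be the initial velocity of the weak geodesic from $u$ to $v$ \cite{C1}. Then $\xi\le v-u$, $\sup|\xi|\le\sup|v-u|$, and by \cite{BB}
\begin{align}\label{slope}
E_\theta(v)-E_\theta(u)=\int_M\xi\,\theta_u^n,\qquad
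\cK_\theta(v)-\cK_\theta(u)\ge-\int_M\xi\,\big(R(\theta_u)-\uR(\theta)\big)\theta_u^n .
\end{align}

\noindent(F6) The same formula extends $\cK_\omega$ to potentials of finite energy, without changing its infimum \cite{BDL}. Any minimizer of the extension is a smooth cscK potential \cite{CC2}. Two cscK metrics in one class differ by an element of $\Aut_0(M)$ \cite{BB}.

\medskip
\noindent(F7) \cite{CC1}. K\"ahler potentials with $\sup\varphi=0$, bounded entropy and bounded $\sup|R(\omega_\varphi)|$ form a bounded set in $W^{4,p}$ for every $p<\infty$.

\medskip
Theorem \ref{stab} will be deduced from the following gap theorem. Note that it does not assume that a cscK metric exists.

\begin{thm}\label{gap}
There is $\nu_0>0$, depending only on $(M,\omega)$, with the following property. Suppose that $[\omega_j]\to[\omega]$, that $R(\omega_j)\ge\uR-o(1)$, and that $\omega_j\to T$ weakly. If all Lelong numbers of $T$ are less than $\nu_0$, then $T$ is a smooth cscK metric.
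\end{thm}

We end this section with some linear algebra. For positive numbers $\lambda_1\le\dots\le\lambda_n$,
\begin{align}\label{amgm}
\sum\lambda_i-n\Big(\prod\lambda_i\Big)^{1/n}\ge\big(\sqrt{\lambda_n}-\sqrt{\lambda_1}\big)^2 .
\end{align}
To see this, replace $\lambda_1$ and $\lambda_n$ by their geometric mean and apply the AM--GM inequality. For two positive Hermitian forms with relative eigenvalues $\lambda_i$, put
\[
d(\gamma,\gamma')=\min\big(1,\max_i|\log\lambda_i|\big).
\]
This is a complete distance on positive Hermitian forms.

\begin{lem}\label{L1}
If $\omega'\in[\omega]$ is K\"ahler and $\int_M|\omega'^n-\omega^n|\le\eta V$ with $\eta\le2$, then
\[
\int_M|\omega'-\omega|_\omega\,\omega^n\le C_n\sqrt\eta\,V .
\]
\end{lem}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\omega'$ and $f$ their product. We have $\int_M\sum\lambda_i\,\omega^n=nV$ and $|f^{1/n}-1|\le|f-1|$. So the integral of the left side of \eqref{amgm} is at most $n\eta V$. Also
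\[
|\lambda_i-f^{1/n}|\le\lambda_n-\lambda_1\le2\sqrt{\lambda_n}\big(\sqrt{\lambda_n}-\sqrt{\lambda_1}\big).
\]
The Cauchy--Schwarz inequality gives $\int_M|\lambda_i-1|\,\omega^n\le(2n\sqrt\eta+\eta)V$.
\end{proof}

\section{Choose the comparison metric}\label{sec3}

Let $\theta$ and $\omega'=\theta+dd^c\varphi$ be K\"ahler forms, with $\sup\varphi=0$. Suppose that $R(\omega')\ge\kappa$ for a smooth function $\kappa$. Take $\tau>0$ such that
\[
\theta-\tau\Ric(\omega)>0\qquad\text{and}\qquad k:=1-\frac{\tau\kappa}n>0 .
\]
By (F1) there is a smooth function $w$ with
\begin{align}\label{chi}
\chi:=\theta-\tau\Ric(\omega)+dd^cw>0,\qquad \chi^n=k^nh\,\omega^n,\qquad h:=e^{(w-\varphi)/\tau}.
\end{align}
Applying $dd^c\log$ to this equation gives
\begin{align}\label{ric}
\Ric(\chi)=\frac{\omega'-\chi}{\tau}-n\,dd^c\log k .
\end{align}
Write $\omega'^n=f\omega^n$. The next lemma is the basis of the paper.

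\begin{lem}\label{key}
We have $h\le f$. If $\kappa$ is constant, then also $R(\chi)\ge\kappa$.
\end{lem}

\begin{proof}
Let $H=\log(f/h)$. We have $dd^c\log f=\Ric(\omega)-\Ric(\omega')$ and $\tau\,dd^c\log h=\chi-\omega'+\tau\Ric(\omega)$. Therefore
\[
\Delta_{\omega'}H=-R(\omega')+\frac{n-\tr_{\omega'}\chi}{\tau}.
\]
At a minimum point of $H$ we get $\tr_{\omega'}\chi\le n-\tau\kappa=nk$. By AM--GM, $\chi^n\le k^n\omega'^n$ at that point, which says that $\min H\ge0$.

It follows that $\chi^n\le k^n\omega'^n$ everywhere, and so $\tr_\chi\omega'\ge n/k$. If $\kappa$ is constant, \eqref{ric} gives $R(\chi)\ge\kappa/k=\kappa+\tau\kappa^2/(nk)\ge\kappa$.
\end{proof}

Except in the proof of Theorem \ref{torus}, we now keep $\theta$ in a fixed $C^\infty$-bounded set close to $\omega$, and we take $\tau\le\tau_0$. Here $\tau_0<1/2$ is so small that $\theta$ and $\theta-\tau\Ric(\omega)$ lie between $\omega/2$ and $2\omega$, and that $1/2\le k\le2$.

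\begin{lem}\label{close}
With constants depending only on $\omega$ and $\sup|\kappa|$, the following hold.
\begin{enumerate}
\item[(a)] $w\le C$ and $\|f-h\|_{L^1}\le C\tau$.
\item[(b)] $\omega'\wedge\chi^{n-1}\ge k^{-1}\chi^n$ and $\int_M(\omega'\wedge\chi^{n-1}-k^{-1}\chi^n)\le C\tau$.
\item[(c)] $\int_Md(\omega',\chi)^2\,\omega'^n\le C\tau$.
\end{enumerate}
Moreover, if $\|e^{-\varphi/\tau}\|_{L^2}\le A$, then
\begin{align}\label{flow}
f\ge c_{\tau,A}\,e^{-\varphi/\tau}\ge c_{\tau,A}>0 .
\end{align}
\end{lem}

\begin{proof}
Since $[\chi]=[\omega']+O(\tau)$ and $k=1+O(\tau)$, the integrals of $h\omega^n$, $f\omega^n$, $k^{-1}\chi^n$ and $\omega'\wedge\chi^{n-1}$ differ by $O(\tau)$. With $h\le f$ and $\tr_\chi\omega'\ge n/k$, this gives (b) and the second part of (a). Jensen's inequality gives $\int_M(w-\varphi)\omega^n\le C\tau$, so $\sup w\le C$ by (F2).

Let $\lambda_i$ be the eigenvalues of $k\omega'$ with respect to $\chi$. Since $\prod\lambda_i\ge1$,
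\[
c\,d(k\omega',\chi)^2\le\sum(\lambda_i-1-\log\lambda_i)\le\sum\lambda_i-n .
\]
By (b), the integral of the right side against $\chi^n$ is at most $C\tau$. Now (c) follows from (a) and $d(k\omega',\omega')\le C\tau$.

If $\|e^{-\varphi/\tau}\|_{L^2}\le A$, then $h$ is bounded in $L^2$, so the oscillation of $w$ is bounded by (F3). Since $\int_Mh\,\omega^n\ge4^{-n}V$, the supremum of $w$ is bounded from below. Thus $w$ is bounded, and \eqref{flow} follows from $f\ge h$.
\end{proof}

On a torus there is no upper restriction on $\tau$, and Lemma \ref{key} already gives stability.

\begin{proof}[Proof of Theorem \ref{torus}]
Scale so that $D=1$, and write $\omega=dd^c|z|^2$ on the universal cover. We may assume that $\varepsilon>0$ is small in terms of $n$.

Let $u$ be $\omega$-plurisubharmonic on $M$ with $\sup u=u(0)=0$. The Voronoi cells of the lattice that meet the unit ball cover it, and they lie in the ball of radius $3$. So the average over $M$ of a nonnegative function is at most $C_n$ times its integral over the latter ball. Apply the local exponential estimate \cite[Proposition 4.4.5]{Ho} to $u+|z|^2$ on the ball of radius $10$. This gives $V^{-1}\int_Me^{-\gamma_nu}\omega^n\le C_n$ for some $\gamma_n>0$.

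Take $\theta=\omega$, $\kappa=-\varepsilon$ and $\tau=\varepsilon^{-1/2}$ in \eqref{chi}. Then $V^{-1}\int_Mh\,\omega^n=k^{-n}=1+O(\sqrt\varepsilon)$. With $v=w-\sup w$, we have
\[
\big|e^{(v-\varphi)/\tau}-1\big|\le\tau^{-1}(|v|+|\varphi|)\,e^{-\varphi/\tau},
\]
and the average of the right side is at most $C_n/\tau$. Since $h$ is a constant multiple of $e^{(v-\varphi)/\tau}$, we obtain $\|h-1\|_{L^1}\le C_n\sqrt\varepsilon\,V$. Finally $f\ge h$ and $\int_Mf\omega^n=V$, so
\[
\|f-1\|_{L^1}=2\|(1-f)_+\|_{L^1}\le2\|h-1\|_{L^1}.
\]
The second estimate follows from Lemma \ref{L1}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

We assume first that $\kappa$ is smooth and that $R(\omega_j)\ge\kappa$. Write
\[
\omega_j=\theta_j+dd^c\varphi_j,\qquad \omega_j^n=f_j\omega^n,\qquad V_j=\int_M\omega_j^n,
\]
where $\theta_j\to\omega$ smoothly and $\sup\varphi_j=0$. The parameter $\tau$ runs over the rational numbers in $(0,\tau_0]$. Let $w_j$, $\chi_j$, $h_j$ be given by \eqref{chi}; we do not show their dependence on $\tau$.

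By (F2), Lemma \ref{close}(a) and a diagonal argument, we may assume that $\varphi_j\to\varphi$ in $L^1$ and almost everywhere, and that for every $\tau$ one of two cases occurs. Either $w_j\to w^\tau$ in $L^1$ and almost everywhere, or $w_j\to-\infty$ uniformly. Then $T=\omega+dd^c\varphi$, and $h_j\to h^\tau$ almost everywhere. In the first case $h^\tau=e^{(w^\tau-\varphi)/\tau}$ is positive almost everywhere, and in the second $h^\tau=0$.

\begin{lem}\label{vol}
Along a subsequence, part (i) of Theorem \ref{main} holds, and
\begin{align}\label{hf}
h^\tau\le f,\qquad \|f-h^\tau\|_{L^1}\le C\tau .
\end{align}
For every compact $K\subset M\setminus Z_\tau$,
\begin{align}\label{defect}
\limsup_j\int_K|f_j-f|\,\omega^n\le C\tau .
\end{align}
Either $f=0$ almost everywhere or $f>0$ almost everywhere.
\end{lem}

\begin{proof}
Lemma \ref{close}(a) and Fatou's lemma give $\|h^\tau-h^{\tau'}\|_{L^1}\le C(\tau+\tau')$. So $h^\tau$ converges in $L^1$ to some $f$ as $\tau\to0$, and $\|f-h^\tau\|_{L^1}\le C\tau$.

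We have $h_j\le C_\tau e^{-\varphi_j/\tau}$, which is bounded in $L^2(K)$ by (F2). Hence $h_j\to h^\tau$ in $L^1(K)$, and \eqref{defect} follows from Lemma \ref{close}(a). Since $Z_\tau$ is a closed null set and $\tau$ is arbitrary, $f_j\to f$ in measure. We pass to a subsequence along which $f_j\to f$ almost everywhere and $\omega_j^n$ converges weakly. Lemma \ref{key} then gives $h^\tau\le f$.

By Fatou's lemma, the weak limit is $f\omega^n+\mu$ with $\mu\ge0$. The remaining claims of (i) follow from \eqref{defect}; for general $\tau\le\tau_0/2$ use a rational number in $[\tau,2\tau]$, and for larger $\tau$ enlarge $C$. If $f$ is not zero, then some $h^\tau$ is not zero, so $f\ge h^\tau>0$ almost everywhere.
\end{proof}

For the rest of the section we assume that $f>0$. Constants may now depend on the sequence, though not on $j$ or $\tau$, and $j$ is large. We first construct a strictly positive barrier under $\varphi_j$. The construction is a smooth form of an envelope argument of Darvas--Di Nezza--Lu \cite{DDL}.

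\begin{lem}\label{barrier}
There are $\delta>0$ and smooth functions $\rho_j\le\varphi_j$ with
\[
\theta_j+dd^c\rho_j\ge2\delta\omega,\qquad \sup\rho_j\ge-C .
\]
\end{lem}

\begin{proof}
By Fatou's lemma there are $N,m>0$ such that $\int_{\{\varphi_j>-N\}}\omega_j^n\ge m$. Fix $b>1$ with $b^n(V_j-m)\le V_j-m/2$, and use (F1) to solve
\[
(\theta_j+dd^c\psi_j)^n=b^ne^{\psi_j-b\varphi_j}\omega_j^n .
\]
At a maximum point of $\psi_j-b\varphi_j$ we have $\theta_j+dd^c\psi_j\le\theta_j+b\,dd^c\varphi_j\le b\omega_j$. Hence $\psi_j\le b\varphi_j$ on $M$. Integrate the equation separately over $\{\varphi_j\le-N\}$ and over its complement. This gives
\[
V_j\le b^n(V_j-m)+b^ne^{\sup\psi_j+bN}V_j,
\]
so $\sup\psi_j\ge-C$. Take $\rho_j=\psi_j/b$, for which $\theta_j+dd^c\rho_j\ge(1-b^{-1})\theta_j$.
\end{proof}

We may assume that $\rho_j\to\rho$ in $L^1$ and almost everywhere. We decrease $\tau_0$ so that
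\begin{align}\label{strict}
\theta_j-\tau\Ric(\omega)+dd^c\rho_j\ge\delta\omega .
\end{align}

\begin{lem}\label{c2}
We have $w_j\ge\rho_j-C$. There is $B>0$, independent of $j$ and $\tau$, such that
\begin{align}\label{two}
c\,\tau e^{B\rho_j}\omega\ \le\ \chi_j\ \le\ C\tau^{1-n}h_je^{-(n-1)B\rho_j}\omega .
\end{align}
\end{lem}

\begin{proof}
At a minimum point of $w_j-\rho_j$, \eqref{strict} gives $\chi_j\ge\delta\omega$, so that $k^nh_j\ge\delta^n$. At this point $w_j-\rho_j\ge w_j-\varphi_j\ge-C$, which proves the first claim.

By \eqref{ric}, $\Ric(\chi_j)\ge-\chi_j/\tau-C\omega$. By \eqref{strict}, $\Delta_{\chi_j}(w_j-\rho_j)\le n-\delta\tr_{\chi_j}\omega$. So for a large fixed $B$, (F4) gives
\[
\Delta_{\chi_j}\big(\log\tr_{\chi_j}\omega-B(w_j-\rho_j)\big)\ge\tr_{\chi_j}\omega-\tau^{-1}-nB .
\]
At a maximum point of the function in brackets we get $\tr_{\chi_j}\omega\le C/\tau$. Since $\rho_j-C\le w_j\le C$, it follows that $\tr_{\chi_j}\omega\le C\tau^{-1}e^{-B\rho_j}$ on $M$. This is the lower bound in \eqref{two}. The upper bound follows from it and from $\chi_j^n=k^nh_j\omega^n$.
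\end{proof}

In particular $w_j$ converges in $L^1$ for every $\tau$. Put $p=4n$ and
\[
Y=\{x:\nu(\rho,x)\ge(pnB)^{-1}\},\qquad U_\tau=M\setminus(Y\cup Z_{\tau/p}).
\]
The set $Y$ is a proper analytic subset which does not depend on $\tau$. By (F2), $e^{-nB\rho_j}$ is bounded in $L^{2p}_{\rm loc}(M\setminus Y)$, and $h_j$ is bounded in $L^{2p}_{\rm loc}(U_\tau)$.

\begin{lem}\label{chiconv}
On $U_\tau$ we have $w^\tau\in W^{2,p}_{\rm loc}$, and the form $\chi^\tau=\omega-\tau\Ric(\omega)+dd^cw^\tau$ satisfies $(\chi^\tau)^n=k^nh^\tau\omega^n$ almost everywhere. Moreover $\chi_j\to\chi^\tau$ in $L^q_{\rm loc}(U_\tau)$ for every $q<p$.
\end{lem}

\begin{proof}
By \eqref{two}, $\Delta_\omega w_j$ is bounded in $L^p_{\rm loc}(U_\tau)$. So $w_j\to w^\tau$ weakly in $W^{2,p}_{\rm loc}$ and locally uniformly. The Monge--Amp\`ere operator is continuous under uniform convergence, and on $W^{2,p}$ it is the pointwise determinant. This gives the equation for $\chi^\tau$, which is therefore positive definite almost everywhere.

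Let $A\Subset U_\tau$ be a measurable set on which $\chi^\tau$ is uniformly positive. Let $\lambda_i$ be the eigenvalues of $\chi_j$ with respect to $\chi^\tau$. By weak convergence, $\int_A\sum\lambda_i\,\omega^n\to n\int_A\omega^n$. Also $\prod\lambda_i=h_j/h^\tau\to1$ almost everywhere. By Fatou's lemma, the integral over $A$ of the left side of \eqref{amgm} tends to zero. Hence each $\lambda_i$ tends to $1$ in measure on $A$. Such sets $A$ exhaust $U_\tau$ up to a null set, so $\chi_j\to\chi^\tau$ in measure. The $L^p_{\rm loc}$ bound gives convergence in $L^q_{\rm loc}$.
\end{proof}

From now on $\chi^\tau$ is regarded as a measurable metric, defined almost everywhere on $M$.

\begin{lem}\label{ae}
We have $\omega_j\to\Tac$ in measure as $j\to\infty$, and $\chi^\tau\to\Tac$ in measure as $\tau\to0$. Furthermore $\Tac^n=f\omega^n$ and
\begin{align}\label{mixed}
\int_M\big|\Tac\wedge(\chi^\tau)^{n-1}-f\omega^n\big|\le C\tau .
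\end{align}
\end{lem}

\begin{proof}
Since $\min(f_j,f)\to f$ in $L^1$, Lemma \ref{close}(c) and Lemma \ref{chiconv} give
\[
\limsup_j\int_Md(\omega_j,\chi^\tau)^2f\omega^n\le C\tau .
\]
Thus $\omega_j$ is a Cauchy sequence for the complete distance $(\int_Md^2f\omega^n)^{1/2}$ on measurable Hermitian metrics. As $f>0$, this distance defines convergence in measure. The limit $\gamma$ is positive definite almost everywhere, it satisfies $\gamma^n=f\omega^n$, and $\chi^\tau\to\gamma$ in measure. By Fatou's lemma $\gamma\le T$ as currents, so $\gamma\le\Tac$.

For the opposite inequality, take $\zeta\in C_c^\infty(U_\tau)$ with $0\le\zeta\le1$. By Lemma \ref{chiconv}, $\chi_j^{n-1}\to(\chi^\tau)^{n-1}$ in $L^2_{\rm loc}$, and $\varphi_j\to\varphi$ in $L^2$. Therefore
\[
\int_M\zeta\,\omega_j\wedge\chi_j^{n-1}
=\int_M(\zeta\theta_j+\varphi_j\,dd^c\zeta)\wedge\chi_j^{n-1}
\longrightarrow\int_M(\zeta\omega+\varphi\,dd^c\zeta)\wedge(\chi^\tau)^{n-1}.
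\]
The last integral is at least $\int_M\zeta\,\Tac\wedge(\chi^\tau)^{n-1}$. Indeed, by a partition of unity we may work in a chart and mollify a potential of $T$. The mollified currents are positive and converge almost everywhere to $\Tac$. The form $(\chi^\tau)^{n-1}$ is closed, so we can integrate by parts and apply Fatou's lemma.

Now use Lemma \ref{close}(b) and let $\zeta$ increase to $1$ on $U_\tau$. We get
\begin{align}\label{mixed2}
\int_M\Tac\wedge(\chi^\tau)^{n-1}\le\int_Mk^{-1}(\chi^\tau)^n+C\tau\le\int_M\gamma^n+C\tau .
\end{align}
Letting $\tau\to0$, Fatou's lemma gives $\int_M\Tac\wedge\gamma^{n-1}\le\int_M\gamma^n$. Since $\Tac\ge\gamma>0$, this forces $\Tac=\gamma$.

Finally, $h^\tau\le f$ and AM--GM give
\begin{align}\label{pointwise}
\Tac\wedge(\chi^\tau)^{n-1}\ge k^{-1}(\chi^\tau)^n .
\end{align}
Together with \eqref{mixed2} and \eqref{hf}, this proves \eqref{mixed}.
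\end{proof}

\begin{lem}\label{curv}
If $T$ is a smooth K\"ahler metric on an open set $U$, then $R(T)\ge\kappa$ on $U$.
\end{lem}

\begin{proof}
Since $Y$ is nowhere dense, it suffices to work on concentric coordinate balls $\mathbb B'\Subset\mathbb B\Subset U\setminus Y$. As $U\cap Z=\emptyset$, we have $\mathbb B\Subset U_\tau$ for every $\tau$. Write $\chi=\chi^\tau$ and
\[
u=\log\frac{h^\tau}f=\frac{w^\tau-\varphi}{\tau}-\log f\ \le0 .
\]
Then $u\in W^{2,p}(\mathbb B)$, and
\begin{align}\label{local}
T-\chi=\tau\Ric(T)-\tau\,dd^cu .
\end{align}

We claim that $|u|\le C\log(1/\tau)$ on $\mathbb B'$ for small $\tau$. On $\mathbb B$ we have $h^\tau\le f\le C$, so the limit of \eqref{two} gives $\|\chi\|_{L^p(\mathbb B)}\le C\tau^{1-n}$. By \eqref{local}, $\|\Delta_\omega u\|_{L^p(\mathbb B)}\le C\tau^{-n}$. Also $\|u\|_{L^1(\mathbb B)}\le C/\tau$, because $\rho-C\le w^\tau\le C$. Since $p>2n$, we get $|\nabla u|\le C\tau^{-n}$ on a fixed neighbourhood of $\overline{\mathbb B'}$.

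On the other hand, the lower bound in \eqref{two} gives
\[
-u\le C+n\log(1/\tau)-nB\rho .
\]
Average this over a ball of radius $\tau^n$ centred in $\mathbb B'$. Since $e^{-nB\rho}\in L^1(\mathbb B)$, Jensen's inequality bounds the average of $-nB\rho$ by $C\log(1/\tau)$. The oscillation of $u$ on this ball is bounded, so the claim follows.

We have $|u|f\le(1+|u|)(1-e^u)f=(1+|u|)(f-h^\tau)$. Hence the claim, \eqref{hf} and \eqref{mixed} give
\begin{align}\label{small}
\int_{\mathbb B'}|u|\,T\wedge\chi^{n-1}\le C\tau\log(1/\tau).
\end{align}

Let $\zeta\ge0$ be a test function on $\mathbb B'$. Wedge \eqref{local} with $\tau^{-1}\zeta\chi^{n-1}$ and integrate by parts. By \eqref{pointwise} and $k^{-1}-1=\tau\kappa/(nk)$,
\[
\int\zeta\Ric(T)\wedge\chi^{n-1}-\int u\,dd^c\zeta\wedge\chi^{n-1}\ \ge\ \int\zeta\,\frac{\kappa}{nk}\,\chi^n .
\]
Let $\tau\to0$. The second integral tends to zero by \eqref{small}. The first integrand converges in measure and is dominated by $C\,T\wedge\chi^{n-1}$, which converges in $L^1$ by \eqref{mixed}. The right side converges by \eqref{hf}. We obtain $\int\zeta R(T)\,T^n\ge\int\zeta\kappa\,T^n$, which proves the lemma.
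\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{closure}]
Let $\kappa$ be continuous and $R(\omega_j)\ge\kappa-o(1)$. Every smooth $\kappa'<\kappa$ satisfies $R(\omega_j)\ge\kappa'$ for large $j$. One choice of $\kappa'$ gives (i) and (ii), by Lemmas \ref{vol} and \ref{ae}, after passing to a subsequence converging almost everywhere. This fixes $T$ and $f$. Lemma \ref{curv} then applies to every such $\kappa'$ and gives (iii).

In the corollary $T=\omega$, so $Z$ is empty and $\int_Mf\omega^n=V>0$. The theorem gives $R(\omega)\ge\kappa$. It also gives, along a subsequence, $\omega_j^n\to\omega^n$ in $L^1$ and $\omega_j\to\omega$ almost everywhere. The forms $\omega_j$ are positive and $\int_M\omega_j\wedge\omega^{n-1}\to V$, so they converge in $L^1$. The same applies to every subsequence, so the whole sequence converges.
\end{proof}

\begin{remark}
Corollary \ref{closure} is false on open manifolds. Let $a$ be any smooth function from the unit disc to $(0,1)$. Fill all but area $1/j$ of the disc by finitely many small disjoint closed squares. By Runge's theorem there is a harmonic function $H_j$ which is at least $j$ on any prescribed set of these squares and at most $-j$ on the others. The metrics $(1+e^{-H_j})^{-1}|dz|^2$ have nonnegative curvature. If the squares of the first kind have local proportion tending to $a$, these metrics converge weakly to $a|dz|^2$.
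\end{remark}

\section{Proof of Theorem \ref{stab}}\label{sec5}

We begin with Theorem \ref{gap}. Let $\omega_j$ be as in its statement. We use the notation of Section \ref{sec4} and Lemma \ref{vol}, with $\kappa=\uR-1$. Write $\uR_j=\uR(\omega_j)$, and use the subscript $j$ for traces, norms and Laplacians of $\omega_j$. Since $R(\omega_j)-\uR_j$ has mean zero and is at least $-o(1)$,
\begin{align}\label{RL1}
\int_M|R(\omega_j)-\uR_j|\,\omega_j^n\to0 .
\end{align}
The next proof uses an auxiliary Monge--Amp\`ere equation, in the manner of Chen--Cheng \cite{CC1} and Guo--Phong--Tong \cite{GPT}.

\begin{lem}\label{improve}
If $\nu_0$ is small enough, then $T$ has zero Lelong numbers and $f\in L^2$.
\end{lem}

\begin{proof}
Let $\nu=\max_x\nu(T,x)$, and fix a small rational $\tau>\nu$. In this proof, constants without the subscript $\tau$ depend only on $(M,\omega)$. Since $Z_\tau$ is empty, $e^{-\varphi_j/\tau}$ is bounded in $L^2(M)$. So \eqref{flow} and \eqref{defect} give
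\begin{align}\label{both}
f_j\ge c_\tau e^{-\varphi_j/\tau}\ge c_\tau,\qquad \limsup_j\|f_j-f\|_{L^1}\le C\tau ,
\end{align}
where $c_\tau$ may also depend on the sequence.

Let $u_j$ solve $\Delta_ju_j=\uR_j-R(\omega_j)$ and have median zero with respect to $\omega^n$. Put $v_j=\max(-1,\min(u_j,1))$. Multiplying the equation by $v_j$ and using \eqref{RL1}, we get $\int_M|\partial v_j|_j^2\,\omega_j^n\to0$. Since $|\partial v_j|_\omega^2\le(\tr_\omega\omega_j)|\partial v_j|_j^2$,
\[
\Big(\int_M|\partial v_j|_\omega\,\omega^n\Big)^2\le\int_M|\partial v_j|_j^2\,\omega_j^n\cdot\int_M\frac{\tr_\omega\omega_j}{f_j}\,\omega^n\to0 .
\]
By the Poincar\'e inequality $v_j\to0$ in $L^1$. Hence $u_j\to0$ in measure.

Choose $\Lambda>0$ with $\Lambda\theta_j+\Ric(\omega)\ge\theta_j$, and let $G_j=\log f_j-u_j-\Lambda\varphi_j$. Then
\begin{align}\label{G}
\Delta_jG_j=-\uR_j-n\Lambda+\tr_j\big(\Ric(\omega)+\Lambda\theta_j\big)\ge-C+\tr_j\theta_j .
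\end{align}
The functions $G_j$ converge in measure to $\log f-\Lambda\varphi$, which is finite almost everywhere. By \eqref{both}, there is $N$ such that $\int_{\{G_j>N\}}\omega_j^n\le C\tau$ for large $j$. So we can choose smooth functions $a_j>0$, equal to $1$ on $\{G_j\ge N+1\}$, with $m_j:=\int_Ma_j\omega_j^n\le C\tau$. By (F1), solve
\[
(\theta_j+dd^c\psi_j)^n=\frac{V_j}{m_j}\,a_j\,\omega_j^n,\qquad\sup\psi_j=0 .
\]
On $\{G_j\ge N+1\}$, AM--GM gives $\Delta_j\psi_j\ge c\,\tau^{-1/n}-\tr_j\theta_j$.

Put $\sigma=C_1\tau^{1/n}$, with $C_1$ large. For small $\tau$ we have $\sigma\le1$, and then \eqref{G} gives $\Delta_j(G_j+\sigma\psi_j)>0$ on $\{G_j\ge N+1\}$. The maximum of $G_j+\sigma\psi_j$ is thus attained outside this set, so $G_j+\sigma\psi_j\le N+1$ on $M$. Let $\psi$ be a subsequential limit of $\psi_j$. It is $\omega$-plurisubharmonic with supremum zero. Using $\varphi\le0$ and \eqref{both}, we get almost everywhere
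\begin{align}\label{sandwich}
\log c_\tau-\frac\varphi\tau\ \le\ \log f\ \le\ N+1-\sigma\psi .
\end{align}

Thus $\varphi-\tau\sigma\psi$ is bounded from below. The Lelong numbers of $\psi$ are uniformly bounded by (F2), so $\nu\le C\tau\sigma\le C_2\tau^{1+1/n}$. Letting $\tau$ decrease to $\nu$, we obtain
\[
\nu\le C_2\,\nu^{1+1/n}.
\]
If $\nu_0$ is small, this forces $\nu=0$. We may then choose $\tau$ with $2\sigma\le\alpha_0$, and \eqref{sandwich} and (F2) show that $f\in L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By Lemma \ref{improve} and (F2), for each fixed $\tau$ the functions $h_j$ are bounded in every $L^q$. So $h_j\to h^\tau$ in $L^2$, and $\|h^\tau\|_{L^2}\le\|f\|_{L^2}$ by \eqref{hf}. As $\tau\to0$, $h^\tau\to f$ in $L^1$. Since $f>0$ by \eqref{both}, $w^\tau=\varphi+\tau\log h^\tau$ converges to $\varphi$ in measure.

Changing the constant $\kappa$ in \eqref{chi} only adds a constant to $w_j$ and leaves $\chi_j$ unchanged. So for small $\tau$, Lemma \ref{key} gives $R(\chi_j)\ge\inf R(\omega_j)\ge\uR-o(1)$. Also $\uR(\chi_j)=\uR+O(\tau)+o(1)$. Hence
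\[
\limsup_j\int_M|R(\chi_j)-\uR(\chi_j)|\,\chi_j^n\le C\tau .
\]

A diagonal argument now gives K\"ahler metrics $\hat\chi_l=\hat\theta_l+dd^c\hat w_l$ with the following properties. The forms $\hat\theta_l$ converge smoothly to $\omega$, and $\hat w_l\to\varphi$ in measure. The densities $\hat\chi_l^n/\omega^n$ are bounded in $L^2$ and converge to $f$ in $L^1$. Finally,
\[
e_l:=\int_M|R(\hat\chi_l)-\uR(\hat\chi_l)|\,\hat\chi_l^n\to0 .
\]
By (F3), $\hat w_l\to\varphi$ uniformly. Therefore $T^n=f\omega^n$, and the energy terms of $\cK_{\hat\theta_l}(\hat w_l)$ converge. The entropy converges too, by the $L^2$ bound. Thus $\cK_{\hat\theta_l}(\hat w_l)\to\cK_\omega(\varphi)$.

Let $v$ be any smooth K\"ahler potential for $\omega$. It is one for $\hat\theta_l$ when $l$ is large, and \eqref{slope} gives
\[
\cK_{\hat\theta_l}(\hat w_l)\le\cK_{\hat\theta_l}(v)+e_l\sup|v-\hat w_l| .
\]
In the limit, $\cK_\omega(\varphi)\le\cK_\omega(v)$. By (F6), $T$ is a smooth cscK metric.
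\end{proof}

It remains to connect an almost cscK metric to a cscK metric without losing the curvature bound. We do this by prescribing a scalar curvature measure. The functional used below appears in the uniqueness proof of Berman--Berndtsson \cite{BB}. Equations of this type are also used in Z. Sha's work on positive scalar curvature; see \cite{Sha} and its references.

\begin{lem}\label{connect}
Suppose that $\omega$ is cscK and $\lambda>0$. Every K\"ahler metric $\omega'\in[\omega]$ with $R(\omega')>\uR-\lambda$ can be joined to $\omega$ by a continuous path of smooth K\"ahler metrics in $[\omega]$ satisfying the same inequality.
\end{lem}

\begin{proof}
The form $\Omega=\lambda^{-1}(R(\omega')-\uR+\lambda)\,\omega'^n$ is a smooth positive volume form of mass $V$. For $s\in[0,1]$ put $\Omega_s=(1-s)\Omega+s\omega^n$, and consider
\begin{align}\label{measure}
\big(R(\omega_\varphi)-\uR+\lambda\big)\,\omega_\varphi^n=\lambda\Omega_s,\qquad\sup\varphi=0 .
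\end{align}
Every solution has $R>\uR-\lambda$, and $\omega'$ is a solution for $s=0$.

Let $\gamma=\omega_\varphi$ be a solution, and put $P=R(\gamma)-\uR+\lambda>0$ and $\cD=\bar\partial\nabla^{1,0}$. By the variation formula for scalar curvature \cite[Chapter 4]{Sz}, the linearization $L$ of the left side of \eqref{measure} satisfies
\[
\int_Mv\,L(u)=-\operatorname{Re}\int_M\big(\langle\cD u,\cD v\rangle_\gamma+P\langle\partial u,\partial v\rangle_\gamma\big)\gamma^n .
\]
So $L$ is elliptic and self-adjoint, and its kernel consists of the constants. The left side of \eqref{measure} always has integral $\lambda V$. By the implicit function theorem, the solutions near $\gamma$ form a smooth curve parametrized by $s$.

Next we show that the set of all solutions is compact. Here constants may depend on $\omega'$ and $\lambda$. Apply (F5) with $u=\varphi$ and $v=0$. Using \eqref{measure} and $\xi\le-\varphi$, we get
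\[
-\cK_\omega(\varphi)\ge\lambda\int_M\xi\,(\omega_\varphi^n-\Omega_s)\ge-\lambda E_\omega(\varphi)+\lambda\int_M\varphi\,\Omega_s ,
\]
that is,
\begin{align}\label{min}
\cK_\omega(\varphi)+\lambda\Big(\int_M\varphi\,\Omega_s-E_\omega(\varphi)\Big)\le0 .
\end{align}
Since $\omega$ is cscK, $\cK_\omega\ge0$ by \eqref{slope}. Also $\int_M\varphi\,\Omega_s\ge-C$ by (F2). Hence $0\le-E_\omega(\varphi)\le C$ and $\cK_\omega(\varphi)\le C$. The energy terms of $\cK_\omega$ are bounded by a multiple of $-E_\omega$, so the entropy is bounded.

The $\omega$-plurisubharmonic functions with $\sup\varphi=0$ and $E_\omega\ge-C$ form a compact subset of $L^1$, and they have zero Lelong numbers \cite{GZ}. Fix a small $\tau$. By (F2), $e^{-\varphi/\tau}$ is bounded in $L^2$, so \eqref{flow} gives $\omega_\varphi^n\ge c\,\omega^n$. Now \eqref{measure} shows that $R(\omega_\varphi)$ is bounded. By (F7), $\varphi$ is bounded in $C^{3,\beta}$. The metrics are therefore uniformly equivalent to $\omega$, and Schauder estimates bound all higher derivatives.

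It follows that the curve of solutions through $\omega'$ extends to $s=1$. There the bracket in \eqref{min} is Aubin's functional $J(\varphi)$, which is positive unless $\varphi$ is constant. So the curve ends at $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
For a K\"ahler metric $\gamma\in[\omega]$, put
\[
\Theta(\gamma)=\inf_{g\in\Aut_0(M)}\int_M|(g^*\gamma)^n-\omega^n| .
\]
Pull-back preserves total variation. So $\Theta$ is invariant under $\Aut_0(M)$, and it is Lipschitz as a function of the measure $\gamma^n$. By Lemma \ref{L1}, it suffices to prove the following for every small $\eta>0$: if $\varepsilon$ is small enough and $R(\gamma)\ge\uR-\varepsilon$, then $\Theta(\gamma)\le\eta$.

Suppose this fails for some small $\eta$. Then there are $\varepsilon_j\to0$ and metrics with $R\ge\uR-\varepsilon_j$ and $\Theta>\eta$. Join them to $\omega$ by Lemma \ref{connect}, with $\lambda=2\varepsilon_j$. Since $\Theta(\omega)=0$, these paths contain metrics $\omega_j$ with
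\[
R(\omega_j)>\uR-2\varepsilon_j,\qquad\Theta(\omega_j)=\eta .
\]
After applying automorphisms, we may assume that $\int_M|\omega_j^n-\omega^n|\le2\eta$.

Let $T$ be the weak limit of a subsequence. By Lemma \ref{L1}, the current $T-\omega$ has mass at most $C\sqrt\eta$. Lelong's monotonicity formula gives, for all $x\in M$ and all small $r$,
\[
\nu(T,x)\le Cr^{2-2n}\int_{B(x,r)}T\wedge\omega^{n-1}\le C\big(r^2+r^{2-2n}\sqrt\eta\big).
\]
Here $C$ depends only on $(M,\omega)$. Choosing first $r$ and then $\eta$ small, we make the right side less than $\nu_0$.

By Theorem \ref{gap}, $T$ is a smooth cscK metric in $[\omega]$. So $\Theta(T)=0$ by (F6). By Corollary \ref{closure}, $\omega_j^n\to T^n$ in $L^1$ along the subsequence, and therefore $\Theta(\omega_j)\to0$. This contradicts $\Theta(\omega_j)=\eta$ and completes the proof.
\end{proof}

\end{document}
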